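# The groups whose Fourier–Stieltjes algebra is operator amenable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the locally compact groups $G$ for which $B(G)$ is operator amenable. This happens exactly when, after passing to an open subgroup of finite index, $B(G)$ is a finite sum of Fourier algebras of quotient groups. The conjecture of Runde and Spronk that $G$ must be compact, which is false in general, is therefore true for all discrete groups and all compactly generated groups. The main tool is a non-commutative version of J. L. Taylor's theorem on $L$-subalgebras of measure algebras. We also show that the groups in question admit no Borel characterization.

## 1. Introduction

Let $G$ be a locally compact group, with Fourier algebra $A(G)$, Fourier–Stieltjes algebra $B(G)$, and Rajchman algebra $B_0(G)=B(G)\cap C_0(G)$. Ruan [Ru] proved that $A(G)$ is operator amenable if and only if $G$ is amenable. Dales, Ghahramani and Helemskii [DGH] proved that $M(G)$ is amenable if and only if $G$ is discrete and amenable. Runde and Spronk [RS1] studied the dual problem: when is $B(G)$ operator amenable?

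**Previous results.**

- Runde and Spronk [RS1] conjectured that $G$ must be compact. They proved this when the amenability constant is less than $5$.
- They later showed that $\mathbb Q_p\rtimes\mathbb Z_p^\times$ is a counterexample [RS2].
- Ghandehari [Gh] showed that $B_0(G)$ has no approximate identity for several classes of groups, including infinite discrete solvable groups. This excludes those groups.
- Spronk [Sp] proved that operator amenability of $B(G)$ forces the Eberlein compactification to have finitely many central idempotents, and the identity component of $G$ to be compact. In particular, the conjecture holds for almost connected groups.

To my knowledge, [Sp] is the strongest previous general result, and the problem was open even for discrete groups.

**New results.** We regard functions on $G/N$ as functions on $G$.

**Theorem A.** *For a locally compact group $G$, the following are equivalent.*

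1. *$B(G)$ is operator amenable.*
2. *There are an open subgroup $G_1$ of finite index and closed normal subgroups $N_1,\dots,N_n$ of $G_1$ such that*
$$B(G_1)=A(G_1/N_1)+\dots+A(G_1/N_n).$$
3. *$G$ is $\sigma$-compact, and there are an open subgroup $G_1$ of finite index and closed normal subgroups $N_1,\dots,N_n$ of $G_1$ such that every irreducible unitary representation of $G_1$ is contained in some $L^2(G_1/N_j)$.*

*If these conditions hold, then $G$ is an increasing union of compact open subgroups, and every unitary representation of $G$ is a direct sum of irreducibles. Moreover, every continuous homomorphism from $G$ to a locally compact group has closed range.*

**Corollary B.** *Suppose that $G$ is discrete, compactly generated, Lie, or maximally almost periodic, or that it has a compact conjugation-invariant neighbourhood of the identity. Then $B(G)$ is operator amenable if and only if $G$ is compact.*

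An *invariant subalgebra* of $B(G)$ is a non-zero closed subalgebra invariant under left and right translations.

**Theorem C.** *Let $\mathcal A$ be an operator amenable invariant subalgebra of $B(G)$. There are an open normal subgroup $G_1$ of finite index, locally compact groups $H_j$, and continuous homomorphisms $\theta_j:G_1\to H_j$ with dense range such that*
$$\mathcal A|_{G_1}=\bigoplus_{j=1}^n A(H_j)\circ\theta_j .$$
*Moreover, $B_0(G)$ is operator amenable if and only if $G$ is amenable and $B_0(G)=A(G)$.*

The groups $H_j$ come from the next theorem, which assumes no amenability. Recall that the dual of an invariant subalgebra is a von Neumann algebra.

**Theorem D.** *Let $Q$ be an invariant subalgebra of $B(G)$ all of whose characters are unitary elements of $Q^*$. Then its Gelfand spectrum $H$ is a locally compact group. Suppose that $Q$ is uniformly dense in $C_0(H)$, as holds if $Q$ is closed under complex conjugation. Then the evaluation homomorphism $\theta:G\to H$ has dense range, and*
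$$A(H)\circ\theta\subset Q\subset B_0(H)\circ\theta .$$

For abelian groups this is Taylor's theorem [Ta], which does not need the density hypothesis and underlies his theory of critical points. His proof uses complex analysis. Walter [Wa] began the study of the corresponding structure in the spectrum of $B(G)$. Our proof uses the symmetry of tensor powers and the spectral theory of one transfer operator.

The last theorem shows that a substantially simpler criterion than Theorem A cannot be expected.

**Theorem E.** *There is a second countable locally compact group $\mathbf G$ such that the closed subgroups $G\le\mathbf G$ with $B(G)$ operator amenable form a non-Borel subset of the Chabauty space of $\mathbf G$.*

## 2. Preliminaries

Representations are continuous and unitary, and $\lambda_G$ denotes the left regular representation. *Completely reducible* means a direct sum of irreducibles. A *state* in $B(G)$ is a positive definite function $\phi$ with $\phi(e)=1$.

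We use the following standard facts freely [Ey, KL].

- The closed two-sided invariant subspaces of $B(G)$ correspond to the central projections of $C^*(G)^{**}$. Hence finite sums of them are closed, and they form a distributive lattice. Each is the closed span $A_\pi$ of the coefficients of a representation $\pi$, and $A_\pi^*=\pi(G)''$. An irreducible representation has a non-zero coefficient in $A_\pi$ if and only if it is contained in $\pi$.
- A continuous homomorphism $G\to H$ with dense range embeds $B(H)$ completely isometrically in $B(G)$.
- If $K$ is compact and normal, then $A(G/K)=A(G)\cap B(G/K)$.
- If $L$ is an open subgroup, restriction maps $B(G)$ onto $B(L)$ and $A(G)$ onto $A(L)$. Extension by zero is completely isometric.

We also quote the following results.

**(Q1)** [Ru, RS1] A completely contractive Banach algebra $\mathcal A$, with multiplication map $\mathsf m$, is operator amenable if and only if it has an approximate diagonal. This is a bounded net $d_\alpha\in\mathcal A\hat\otimes\mathcal A$ with $ud_\alpha-d_\alpha u\to0$ and $u\,\mathsf m(d_\alpha)\to u$ for all $u$. Operator amenability passes to unitizations, to images under completely bounded surjective homomorphisms, and to closed ideals with a bounded approximate identity.

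**(Q2)** (Leptin; see [KL].) $A(G)$ has a bounded approximate identity if and only if $G$ is amenable.

**(Q3)** (Kakutani–Kodaira; see [HR, 8.7].) If $G$ is $\sigma$-compact, every $u\in B(G)$ factors through a second countable quotient $G/K$ with $K$ compact.

**(Q4)** [BT] If $H$ is second countable and $B_0(H)=A(H)$, then $\lambda_H$ is completely reducible.

**(Q5)** [Je] If all representations of a non-zero $C^*$-algebra $\mathfrak A$ are completely reducible, then $\mathfrak A$ contains a projection $p\ne0$ with $p\mathfrak Ap=\mathbb Cp$. All representations of a separable $C^*$-algebra with countable spectrum are completely reducible.

**(Q6)** Let $G$ be second countable. If $G$ is compactly generated and does not have property (T), then $\overline H^1(G,\pi)\neq0$ for some irreducible $\pi$ [Sh]. If $G$ is unimodular and amenable, then $\overline H^1(G,\lambda_G)=0$ [KPV].

**(Q7)** [SŻ] Let $\mathcal S\subset\mathcal S'$ be commuting families of bounded operators on a Banach space. Every joint approximate eigenvalue of $\mathcal S$ extends to one of $\mathcal S'$.

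**Lemma 2.1.** *Let $\theta:G\to H$ be a continuous homomorphism with dense range. If $v\circ\theta\in C_0(G)$ for some non-zero continuous function $v$ on $H$, then $\theta$ is a quotient map with compact kernel.*

*Proof.* Some non-empty open set $U=\{|v|>\varepsilon\}$ has relatively compact preimage. The translates of $U$ by $\theta(G)$ cover $H$. So $\theta$ is proper, hence closed and onto. ∎

## 3. The non-commutative Taylor theorem

**Proposition 3.1.** *Let $H$ be locally compact, and let $Q\subset B_0(H)$ be an invariant subalgebra that is uniformly dense in $C_0(H)$. If every character of $Q$ is evaluation at a point of $H$, then $A(H)\subset Q$.*

We keep these hypotheses until the proposition is proved. Write $v_t(x)=v(t^{-1}x)$. Then $(v_s)_t=v_{ts}$, each map $v\mapsto v_t$ is an isometric automorphism of $Q$, and $t\mapsto v_t$ is norm continuous. Fix a state $\phi\in Q$.

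### Products of translates

**Lemma 3.2.** *Let $u\in Q$ with $\|u\|\le1$, and let $m\geq2$. There is a compact set $E\subset H$ such that*
$$\|u_{t_1}\cdots u_{t_m}\|^2\le \frac{3}{2\,m!}$$
*whenever $t_i^{-1}t_j\notin E$ for all $i\neq j$.*

*Proof.* Write $u=\langle\pi(\cdot)\xi,\eta\rangle$, where $\|\xi\|,\|\eta\|\le1$ and all coefficients of $\pi$ lie in $Q$. Let $P$ be the projection onto the symmetric tensors. Since $\pi^{\otimes m}(x)\xi^{\otimes m}$ is symmetric,
$$u_{t_1}\cdots u_{t_m}=\big\langle\pi^{\otimes m}(\cdot)\xi^{\otimes m},\,P(\pi(t_1)\eta\otimes\dots\otimes\pi(t_m)\eta)\big\rangle .$$
The second vector has squared norm
$$\frac1{m!}\sum_{\sigma\in S_m}\prod_i\langle\pi(t_i)\eta,\pi(t_{\sigma(i)})\eta\rangle .$$
The identity permutation contributes at most $1$ to the sum. The other terms are as small as we wish when $E$ is large, because the coefficients of $\pi$ vanish at infinity. ∎

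**Lemma 3.3.** *If $H$ is not compact and $v,w\in Q$, then*
$$\lim_{k\to\infty}\Big(\limsup_{t\to\infty}\|v^kw_t^k\|\Big)^{1/k}=0 .$$

*Proof.* The formula
$$\beta\Big(\sum a_i\otimes b_i\Big)=\limsup_{t\to\infty}\Big\|\sum a_i(b_i)_t\Big\|$$
defines a submultiplicative seminorm on the algebraic tensor product $Q\otimes Q$. The limit in the statement is the spectral radius of $v\otimes w$ for $\beta$.

If it is positive, there is a character $\chi$ of $Q\otimes Q$ with $|\chi|\le\beta$. A character of $Q\otimes Q$ is a tensor product of two characters of $Q$, so $\chi(a\otimes b)=a(x)b(y)$ for some $x,y\in H$. Lemma 3.2 with $m=2$ now gives the contradiction
$$1=\chi(\phi_x\otimes\phi_y)\le\limsup_{t\to\infty}\|\phi_x\phi_{ty}\|\le\sqrt{3/4}. \qquad ∎$$

If $Y$ is a contractive Banach $Q$-module, let $\|v\|_Y$ denote the norm of $v$ as an operator on $Y$.

**Lemma 3.4.** *Let $u\in Q$ with $\|u\|\le1$. If*
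$$\lim_{k\to\infty}\ \sup_{t\in H}\|u_t^k\|_Y^{1/k}=0,\tag{3.1}$$
*then $\displaystyle\lim_{n\to\infty}\ \sup_{t_1,\dots,t_n}\|u_{t_1}\cdots u_{t_n}\|_Y^{1/n}=0$.*

*Proof.* Fix $0<\varepsilon<1/3$. Choose $D\geq1$ with $\|u_t^i\|_Y\le D\varepsilon^i$ for all $t$ and $i$, and choose $k$ with $2^kD\le3^k$. Let $W$ be an open neighbourhood of $e$ such that $\|u_s-u\|\le\varepsilon$ for $s\in W$.

Suppose that $t_1,\dots,t_k\in tW$. Writing $u_{t_j}=u_t+(u_{t_j}-u_t)$ and expanding gives
$$\|u_{t_1}\cdots u_{t_k}\|_Y\le D(2\varepsilon)^k\le(3\varepsilon)^k .$$
By Lemma 3.2, there are $m$ and a symmetric compact set $E\ni e$ such that $\|u_{t_1}\cdots u_{t_m}\|\le(3\varepsilon)^m$ for every *separated* family, meaning one with $t_i^{-1}t_j\notin E$ for $i\ne j$.

Cover $E$ by $l$ left translates of $W$. Consider any family of $mlk$ points, with repetitions allowed. If a maximal separated subfamily has fewer than $m$ members, then the whole family lies in fewer than $ml$ left translates of $W$. So the family contains either $m$ separated points or $k$ points in one left translate of $W$.

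We can therefore remove such blocks from $t_1,\dots,t_n$ until fewer than $mlk$ points remain. This gives $\|u_{t_1}\cdots u_{t_n}\|_Y\le(3\varepsilon)^{n-mlk}$. ∎

### A transfer operator

Fix $f\in C_c(H)$ with $f\geq0$, $f(e)>0$ and $\int f=1$. For $u\in Q$ with $\|u\|\le1$, put
$$Tv=u\,(f*v)=u\int f(s)v_s\,ds .$$
This operator acts on $Q$ and on $C_b(H)$. On $C_b(H)$ it is compact by Arzelà–Ascoli, and its range lies in $C_0(H)$.

**Lemma 3.5.** *Every non-zero approximate eigenvalue $\zeta$ of $T$ on $Q$ is an eigenvalue of $T$ on $C_b(H)$.*

*Proof.* Let $Z=C_b(H,Q)$, with the supremum norm and with $Q$ acting by $(vF)(t)=vF(t)$. Define
$$(SF)(t)=u_t\int f(s)F(ts)\,ds .$$
The operator $S$ commutes with the action of $Q$. It maps bounded sets to equicontinuous sets, since
$$\|SF(tr)-SF(t)\|\le(\|u_r-u\|+\|f_r-f\|_1)\|F\| .$$
Let $C_k\subset Q$ be the compact set of products $u\,u_{s_1}u_{s_1s_2}\cdots u_{s_1\cdots s_{k-1}}$ with $s_j\in\operatorname{supp}f$. Iterating the definition of $S$ gives
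$$\|(S^kF)(t)\|\le\max_{w\in C_k}\|w_tF\|.\tag{3.2}$$

*Step 1: an observation.* Let $\mathcal U$ be an ultrafilter. Let $F_i\in Z$ be unit vectors with $\lim_{\mathcal U}\|SF_i-\zeta F_i\|=0$, and let $t_i\in H$ satisfy $\|F_i(t_i)\|\geq1/2$. Make the ultrapower $Z_{\mathcal U}$ a $Q$-module by
$$v(E_i)=(v_{t_i}E_i).$$
Then no closed submodule $Y$ containing $(F_i)$ satisfies (3.1).

Indeed, (3.2) and the compactness of $C_k$ give $|\zeta|^k/2\le\max_{w\in C_k}\|w\|_Y$ for all $k$. By Lemma 3.4, this is incompatible with (3.1).

*Step 2: a joint approximate eigenvector.* Choose unit vectors $v_n\in Q$ with $Tv_n-\zeta v_n\to0$, and put $F_n(t)=(v_n)_t$. Then $SF_n(t)=(Tv_n)_t$, so $SF_n-\zeta F_n\to0$. Apply Step 1 with a free ultrafilter on $\mathbb N$, with $t_n=e$, and with $Y$ the $\zeta$-eigenspace of $S$ in $Z_{\mathcal U}$.

The invertible isometries $(\alpha_hF)(t)=F(h^{-1}t)_h$ commute with $S$ and satisfy $\alpha_h(vF)=v_h\,\alpha_hF$. Hence $\|u_h^k\|_Y=\|u^k\|_Y$ for all $h\in H$. By Step 1, $u$ is not quasinilpotent on $Y$, so it has an approximate eigenvalue $\mu\neq0$ there.

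Thus $(\zeta,\mu)$ is a joint approximate eigenvalue of $(S,u)$ on $Z$. By (Q7) it extends to $\{S\}\cup Q$. The extension is a character on $Q$, non-zero because $\mu\ne0$. We obtain a point $x\in H$, a new ultrafilter $\mathcal U$, and unit vectors $F_i\in Z$ with
$$\lim_{\mathcal U}\|SF_i-\zeta F_i\|=0,\qquad \lim_{\mathcal U}\|vF_i-v(x)F_i\|=0\quad(v\in Q).\tag{3.3}$$
Choose $t_i$ with $\|F_i(t_i)\|\geq1/2$.

*Step 3: the $t_i$ converge along $\mathcal U$.* Otherwise $t_i\to\infty$. Let
$$Y=\{(E_i)\in Z_{\mathcal U}:\ \lim_{\mathcal U}\|\phi_xE_i-E_i\|=0\}.$$
This is a closed submodule for the action in Step 1, and it contains $(F_i)$ by (3.3). For fixed $t$, the element $u_t^k$ acts on $Y$ by $(E_i)\mapsto(\phi_x^ku_{t_it}^kE_i)$. Therefore
$$\sup_t\|u_t^k\|_Y\le\limsup_{s\to\infty}\|\phi_x^ku_s^k\| .$$
By Lemma 3.3, $Y$ satisfies (3.1). This contradicts Step 1.

*Step 4: the eigenfunction.* Choose $\ell_i\in Q^*$ of norm one with $|\ell_i(F_i(t_i))|\geq1/2$. The functions $\ell_i\circ F_i$ differ uniformly by $o(1)$ from the equicontinuous functions $\zeta^{-1}\ell_i\circ SF_i$. So they converge locally uniformly along $\mathcal U$ to some $g\in C_b(H)$. By Step 3, $g\neq0$. By (3.3),
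$$\zeta g(t)=u(t^{-1}x)\int f(s)g(ts)\,ds .$$
Hence $h(y)=g(xy^{-1})$ satisfies $Th=\zeta h$. ∎

*Proof of Proposition 3.1.* We first choose $u$. Take $0\neq h\in C_c(H)$ with $h\geq0$. Then $f*h>0$ on $\operatorname{supp}h$, so $h=u_0(f*h)$ for some $u_0\in C_c(H)$. The compact operator $v\mapsto u_0(f*v)$ on $C_b(H)$ thus has eigenvalue $1$. An isolated part of the spectrum persists under small perturbations. Approximating $u_0$ uniformly from $Q$ and rescaling, we obtain $u\in Q$ with $\|u\|\le1$ for which $T$ has an eigenvalue $\zeta\neq0$ on $C_b(H)$.

Let $\Sigma$ be the spectrum of $T$ on $C_b(H)$ together with $0$. It is countable. Boundary points of the spectrum of $T$ on $Q$ are approximate eigenvalues, so they lie in $\Sigma$ by Lemma 3.5. Since $\mathbb C\setminus\Sigma$ is connected and unbounded, the whole spectrum of $T$ on $Q$ lies in $\Sigma$.

Off $\Sigma$, the resolvent of $T$ on $C_b(H)$ therefore preserves $Q$. So does the Riesz projection $P$ at $\zeta$. The range of $P$ is finite-dimensional and lies in $C_0(H)$. As $Q$ is dense in $C_0(H)$, this range equals $P(Q)\subset Q$. Thus there is $0\ne v\in Q$ with $Tv=\zeta v$.

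Write $u=u'+u''$ with $u'\in C_c(H)$ and $\|u''\|_\infty<|\zeta|$. The operator $T''w=u''(f*w)$ has norm less than $|\zeta|$ on both $C_b(H)$ and $L^2(H)$, and
$$(\zeta-T'')v=u'(f*v)\in C_c(H).$$
The Neumann series shows that $v\in L^2(H)$.

The $L^2$-closure of $Q\cap L^2(H)$ is thus non-zero. It is invariant under left translations and under multiplication by $C_0(H)$, so it is all of $L^2(H)$. For $w\in Q\cap L^2(H)$ and $g\in C_c(H)$, the function
$$x\mapsto\langle\lambda_H(x)g,\bar w\rangle=\int w(xy)g(y)\,dy$$
is an integral of right translates of $w$, and so lies in $Q$. These functions are dense in $A(H)$. ∎

*Proof of Theorem D.* Write $Q^*=\pi(G)''$. The adjoint of multiplication is the normal unital $*$-homomorphism
$$\nabla:Q^*\to Q^*\bar\otimes Q^*,\qquad \nabla\pi(g)=\pi(g)\otimes\pi(g).$$
The characters are the non-zero solutions of $\nabla s=s\otimes s$. Solutions are closed under products and adjoints, so $H$ is a group of unitaries. On unitaries the weak$^*$ and strong topologies agree. Hence $H$ is a locally compact group in the Gelfand topology.

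Since $H\supset\pi(G)$ generates $Q^*$, the Gelfand transform identifies $Q$ isometrically with the coefficient space of the identity representation of $H$. This is an invariant subalgebra of $B_0(H)$, so it contains $A(H)$ by Proposition 3.1. Finally, $v\mapsto v\circ\theta$ is injective on $A(H)$, so $\theta(G)$ is dense. ∎

## 4. Operator amenable invariant subalgebras

Let $\mathcal A$ be an invariant subalgebra of $B(G)$ with an approximate diagonal $(d_\alpha)$ bounded by $C\geq 1$. Let $M=\mathcal A^*=\pi(G)''$, with comultiplication $\nabla=\mathsf m^*$ as above. It is coassociative and cocommutative. Recall that $\mathcal A\hat\otimes\mathcal A$ is the predual of $M\bar\otimes M$.

A von Neumann algebra acts on its predual by $\langle a\cdot u,x\rangle=\langle u,xa\rangle$. Call $a\in M_+$ *decreasing* if
$$\nabla a\le a\otimes1,$$
or equivalently $\nabla a\le1\otimes a$. Sums and support projections of decreasing elements are decreasing. Let $\mathcal D$ be the set of decreasing projections. It contains $0$ and $1$, and is closed under finite joins and under products of commuting elements.

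The annihilator of a closed left-invariant subspace of $\mathcal A$ is a weak$^*$-closed left ideal $Mr$, where $r$ is a projection. So these subspaces are exactly the spaces
$$I(r)=\{u:r\cdot u=0\}=(1-r)\cdot\mathcal A .$$
The space $I(r)$ is an ideal if and only if $\nabla(r)((1-r)\otimes1)=0$, that is, if and only if $r\in\mathcal D$.

*Every such ideal has a bounded approximate identity.* Indeed, put $v_\alpha=\mathsf m((1\otimes(1-r))\cdot d_\alpha)\in I(r)$. For $u\in I(r)$,
$$u-uv_\alpha=\mathsf m((1\otimes r)\cdot(ud_\alpha))+o(1)=\mathsf m((1\otimes r)\cdot(d_\alpha u))+o(1)=o(1).$$

The next lemma extends the principle, used in [RS1] and [Sp], that each layer of a decomposition takes a definite share of the norm of the diagonal.

**Lemma 4.1.** *Let $a$ be decreasing, $b=a^{1/2}$ and $L=8C$. If the spectrum of $b$ contains positive numbers $t_1,\dots,t_n$ with $t_{j+1}>L^2t_j$, then $n\le4C^2$.*

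*Proof.* Since $(\nabla b)^2\le(1\otimes b)^2$, we have $\nabla b=c(1\otimes b)$ for a contraction $c\in M\bar\otimes M$. For $w\in\mathcal A\hat\otimes\mathcal A$ and $u\in\mathcal A$,
$$b\cdot\mathsf m(w)=\mathsf m(\nabla b\cdot w),\qquad (1\otimes b)\cdot(wu)=(\mathrm{id}\otimes\mathsf m)\big((1\otimes\nabla b)\cdot(w\otimes u)\big).$$
Consequently
$$\|b\cdot\mathsf m(w)\|\le\|(1\otimes b)\cdot w\|,\qquad\|(1\otimes b)\cdot(wu)\|\le\|w\|\,\|b\cdot u\|.\tag{4.1}$$

Let $t>0$ lie in the spectrum of $b$. Let $q,P_-,P_0,P_+$ be the spectral projections of $b$ for
$$[t/2,2t],\qquad[0,t/L),\qquad[t/L,Lt],\qquad(Lt,\infty).$$
Choose a state $u\in\mathcal A$ with $q\cdot u=u$. Then $\|b\cdot u\|\le2t$. By (4.1),
$$\big\|q\cdot\mathsf m\big((1\otimes P_-)\cdot(ud_\alpha)\big)\big\|\le\frac2t\,\|(1\otimes bP_-)\cdot(ud_\alpha)\|\le\frac{2C}L=\frac14$$
and
$$\|(1\otimes P_+)\cdot(ud_\alpha)\|\le\frac1{Lt}\|(1\otimes b)\cdot(d_\alpha u)\|+o(1)\le\frac14+o(1).$$
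Since $q\cdot\mathsf m(ud_\alpha)\to u$, it follows that
$$\liminf_\alpha\|(1\otimes P_0)\cdot d_\alpha\|\geq1/2 .$$

The projections $P_0^{(j)}$ belonging to $t_1,\dots,t_n$ are mutually orthogonal. Writing $d_\alpha$ as a vector functional shows that $\sum_j\|(1\otimes P_0^{(j)})\cdot d_\alpha\|^2\le\|d_\alpha\|^2$. Hence $n/4\le C^2$. ∎

Call $s\in M$ *group-like* if $\nabla s=s\otimes s$. Such an element is zero or a character, so $\|s\|\le1$.

**Corollary 4.2.**

*(a) If $a$ is decreasing with support $r$, then $a\geq cr$ for some $c>0$.*

*(b) Every chain $0=r_0<r_1<\dots<r_n$ in $\mathcal D$ has $n\le4C^2$.*

*(c) Positive group-like elements are projections in $\mathcal D$, and any two of them commute.*

*Proof.* (a) By Lemma 4.1, the spectrum of $a$ does not accumulate at $0$.

(b) The element $\sum c_jr_j$ with $c_j>0$ is decreasing. The coefficients can be chosen to give it any $n$ distinct positive eigenvalues. Apply Lemma 4.1.

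(c) A positive group-like $s$ is decreasing. Its spectrum is closed under multiplication, because it contains the spectrum of $\nabla s=s\otimes s$. By (a) the spectrum misses $(0,1)$, so $s$ is a projection. If $p$ and $q$ are group-like projections, then $pqp$ is positive and group-like, hence a projection. This forces $pq=qp$. ∎

The next lemma shows that no layer of $\mathcal A$ is a radical algebra.

**Lemma 4.3.** *Let $r<r'$ in $\mathcal D$, with no element of $\mathcal D$ strictly between them. Then $r'=r\vee p$ for a group-like projection $p$.*

*Proof.* Choose a state $\phi\in\mathcal A$ supported by $r'-r$. Then $\phi\in I(r)$. Put
$$a=(\phi\otimes\mathrm{id})\nabla r',\qquad\text{so that}\qquad\langle v,a\rangle=\langle\phi v,r'\rangle .$$
We have $0\le a\le r'$. By coassociativity,
$$\nabla a=(\phi\otimes\mathrm{id}\otimes\mathrm{id})(\nabla\otimes\mathrm{id})\nabla r'\le(\phi\otimes\mathrm{id}\otimes\mathrm{id})(\nabla r'\otimes1)=a\otimes1 .$$
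If $(v_\alpha)$ is an approximate identity of $I(r)$, then $\langle v_\alpha,a\rangle\to\langle\phi,r'\rangle=1$. So $a$ is not supported by $r$. The support of the decreasing element $a+r$ must therefore be $r'$. By Corollary 4.2(a), $a+r\geq cr'$ for some $c>0$.

Each $\phi^k$ is a state in $I(r)$, so
$$\langle\phi^{k+1},r'\rangle=\langle\phi^k,a+r\rangle\geq c\,\langle\phi^k,r'\rangle .$$
As $r'$ annihilates $I(r')$, the image of $\phi$ in $\mathcal A/I(r')$ has spectral radius at least $c$. Hence some character $s$ annihilates $I(r')$ but not $\phi$. Then $s=sr'$ and $s\neq sr$. The group-like projection $p=s^*s$ satisfies $r<r\vee p\le r'$, so $r\vee p=r'$. ∎

**Corollary 4.4.** *$\mathcal D$ is finite.*

*Proof.* By Corollary 4.2(b) and Lemma 4.3, every element of $\mathcal D$ is a finite join of group-like projections. So the elements of $\mathcal D$ commute. Fix a maximal chain $0=r_0<\dots<r_n=1$. For $r\in\mathcal D$, the projection $r_{j-1}\vee rr_j\in\mathcal D$ equals $r_{j-1}$ or $r_j$. Thus $r$ is a sum of some of the projections $r_j-r_{j-1}$. ∎

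The following is the operator version of Sheinberg's argument for amenable uniform algebras [She].

**Lemma 4.5.** *A commutative operator amenable algebra $Q$ with spectrum $H$ has uniformly dense image in $C_0(H)$.*

*Proof.* Let $\mu\in M(H)$ annihilate the image. Let $\rho$ be the representation of $Q$ on $\mathcal H=L^2(|\mu|)$ by multiplication. It is completely bounded, since it maps into a commutative $C^*$-algebra. Let $P$ be the projection onto the closure $\mathcal H_0$ of the image of $Q$ in $\mathcal H$.

The derivation $u\mapsto\rho(u)P-P\rho(u)$ takes values in the dual operator bimodule $P\mathcal B(\mathcal H)(1-P)$. So it is implemented by some $x$ in that module. Then $P-x$ has range $\mathcal H_0$ and commutes with $\rho(Q)$. By Fuglede's theorem and Stone–Weierstrass, it commutes with $C_0(H)$. Hence $\mathcal H_0$ is $C_0(H)$-invariant. Since $Q$ has no common zero, $\mathcal H_0=\mathcal H$, and so $\mu=0$. ∎

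*Proof of Theorem C.* The group $G$ acts continuously on the finite set $\mathcal D$ by conjugation. Let $G_1$ be the kernel of this action. The algebra $\mathcal A|_{G_1}$ is the predual of $\pi(G_1)''$ and is operator amenable. Its decreasing projections belong to $\mathcal D$, so they are central in $\pi(G_1)''$. We may therefore assume that $G=G_1$ and that $\mathcal D$ is central.

Take a maximal chain $0=r_0<\dots<r_n=1$ and write $r_j=r_{j-1}\vee p_j$ as in Lemma 4.3. Then
$$\mathcal A=\bigoplus_j Q_j,\qquad Q_j=(r_j-r_{j-1})\cdot\mathcal A .$$
Because $p_j$ is group-like, $u\mapsto p_j\cdot u$ is a completely contractive homomorphism. It commutes with translations and maps $I(r_{j-1})$ onto $Q_j$ with kernel $I(r_j)$. By (Q1), $Q_j$ is an operator amenable invariant subalgebra.

Closed ideals of $I(r_{j-1})$ are ideals of $\mathcal A$, since $I(r_{j-1})$ has an approximate identity. By maximality of the chain, $Q_j$ therefore has no non-trivial closed left-invariant ideal. Corollary 4.2(c), applied to $Q_j$, gives $s^*s=ss^*=1$ for every character $s$ of $Q_j$.

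By Lemma 4.5, Theorem D applies to $Q_j$ and its spectrum $H_j$. It shows that $A(H_j)\circ\theta_j$ is a non-zero closed invariant ideal of $Q_j$. So it equals $Q_j$. This proves the decomposition.

Now suppose that $B_0(G)$ is operator amenable. Its invariant ideal $A(G)$ has a bounded approximate identity, so $G$ is amenable. Apply the decomposition to $\mathcal A=B_0(G)$. By Lemma 2.1, each $\theta_j$ is a quotient map with compact kernel, so $B_0(G)|_{G_1}\subset A(G_1)$. Translating to the finitely many cosets of $G_1$ gives $B_0(G)=A(G)$. The converse is Ruan's theorem. ∎

## 5. Proof of Theorem A

### 5.1. (1) implies (2)

Let $B(G)$ be operator amenable. As above, $A(G)$ has a bounded approximate identity, so $G$ is amenable.

*The group $G$ is $\sigma$-compact.* Otherwise there are $\sigma$-compact open subgroups $L_1\subset L_2\subset\cdots$, each of infinite index in the next. Let $I_k$ be the closure of the set of elements of $B(G)$ supported on finitely many left cosets of $L_k$. The $I_k$ are increasing closed left-invariant ideals, and $1_{L_{k+1}}\in I_{k+1}\setminus I_k$. This contradicts Corollary 4.2(b).

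Replacing $G$ by the subgroup $G_1$ of Theorem C, we may assume that
$$B(G)=\bigoplus_jA(H_j)\circ\theta_j .$$
In the next three steps, $\theta:G\to H$ is any continuous homomorphism with dense range in a locally compact group.

*Step 1: $B_0(H)=A(H)$.* By distributivity, it suffices to treat $0\neq u\in B_0(H)$ with $u\circ\theta=v\circ\theta_j$ for some $j$ and some $v\in A(H_j)$. Let $H'$ be the closure of $(\theta,\theta_j)(G)$ in $H\times H_j$. The functions $u$ and $v$ pull back to the same function $w$ on $H'$, and $w\in C_0(H')$.

By Lemma 2.1, both coordinate projections of $H'$ are quotient maps with compact kernel. Hence $w\in A(H')$, and so $u\in A(H)$.

*Step 2: all representations of $G$ are completely reducible.* Each $H_j$ is $\sigma$-compact. By (Q3), each element of $A(H_j)$ lies in $A(H_j/K)$ for a second countable quotient $H_j/K$. By Step 1 and (Q4), $\lambda_{H_j/K}$ is completely reducible. Its irreducible summands remain irreducible on $G$. Thus the coefficients of irreducible representations span a dense subspace of $B(G)$, which is the claim.

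*Step 3: $\theta$ is a quotient map.* Amenability and complete reducibility pass to $G/\ker\theta$, so we may assume that $\theta$ is injective. We first show that $\pi=\lambda_H\circ\theta$ weakly contains $\lambda_G$.

Fix a compact neighbourhood $U$ of $e$ in $G$. For compact neighbourhoods $W$ of $e$ in $H$, put
$$\phi_W=\langle\pi(\cdot)1_W,1_W\rangle\geq0,\qquad c_W=\int_U\phi_W>0 .$$
The function $\phi_W$ is supported in $\theta^{-1}(WW^{-1})$. By injectivity, the part of this set in any fixed compact neighbourhood of $e$ shrinks to $\{e\}$ as $W$ shrinks. So $c_W^{-1}\phi_W\,dg\to\delta_e$ vaguely. For $h\in C_c(G)$ this gives
$$c_W^{-1}\|\pi(h)1_W\|^2\to(h^**h)(e)=\|h\|_2^2 .$$
Applying this to $h$ and to $f*h$ gives $\|\lambda_G(f)\|\le\|\pi(f)\|$ for all $f\in C_c(G)$.

Since $G$ is amenable, both $\lambda_G$ and $\pi$ are therefore faithful on $C^*(G)$. By Step 2 and (Q5), there are a projection $p\neq0$ in $C^*(G)$ and a state $\phi$ with $pap=\phi(a)p$ for all $a$. Unit vectors in the ranges of $\lambda_G(p)$ and $\pi(p)$ both have coefficient $\phi$. Thus $\phi\in C_0(G)\cap(A(H)\circ\theta)$, and Lemma 2.1 applies.

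Step 3 gives $H_j\cong G/\ker\theta_j$. This proves (2).

### 5.2. Groups satisfying (2)

Say that $G$ has *property (S)* if $B(G)=\sum_{j=1}^nA(G/N_j)$ for some closed normal subgroups $N_j$. Every irreducible representation is then contained in some $\lambda_{G/N_j}$.

Property (S) passes to open subgroups, by restriction. It also passes to quotients, because
$$B(G/N)=\sum_j\big(A(G/N_j)\cap B(G/N)\big).\tag{5.1}$$
The $j$-th term is $A(G/\overline{NN_j})$ if the image of $N$ in $G/N_j$ is relatively compact, and is zero otherwise.

**Proposition 5.1.** *A compactly generated group $G$ with property (S) is compact.*

*Proof.* We first show that $G$ is amenable. Choose $f=f^*\geq0$ in $C_c(G)$ such that $\{f>0\}$ contains $e$ and generates $G$. Since $\lambda_G(f)$ preserves positivity, $\rho=\|\lambda_G(f)\|$ is the top of its spectrum. Choose a pure state of $C_r^*(G)$ taking the value $\rho$ at $f$. Its GNS representation is contained in some $\lambda_{G/N_j}$.

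That representation is weakly contained in $\lambda_G$ and trivial on $N_j$. So $N_j$ is amenable, and $\lambda_{G/N_j}$ is weakly contained in $\lambda_G$. Hence $\rho$ is both the norm and an eigenvalue of $\lambda_{G/N_j}(f)$.

We apply the Perron–Frobenius argument. If $\xi$ is a real eigenfunction for $\rho$, then $|\xi|$ also maximizes the quadratic form, so $\xi_+$ and $\xi_-$ lie in the eigenspace. A non-zero non-negative eigenfunction is continuous and everywhere positive, because $\{f>0\}$ generates $G$. Thus every real eigenfunction has constant sign, and the eigenspace is one-dimensional. It is invariant under the right regular representation, so $G/N_j$ is compact. Therefore $G$ is amenable.

Suppose now that $G$ is not compact. By (Q3) it has non-compact second countable quotients. Replace $G$ by one for which (S) holds with the fewest terms.

Then each $N_j$ is compact or cocompact. To see this, note that some $N_i$ is compact, since $A(G)$ meets some $A(G/N_i)$ non-trivially. If $N_j$ were neither compact nor cocompact, the $i$-th term of (5.1) would vanish for $N=N_j$, contradicting minimality.

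The space $B(G)$ is separable by (S). So $G$ is unimodular: otherwise the imaginary powers of the modular function would give uncountably many characters at mutual distance $2$.

Being amenable and non-compact, $G$ does not have property (T). By (Q6), there is an irreducible $\pi$ with $\overline H^1(G,\pi)\neq0$, and $\pi$ is not contained in $\lambda_G$. Hence $\pi$ factors through a compact quotient $G/N$ and is finite-dimensional.

Let $b$ be an unbounded cocycle for $\pi$. Its restriction to $N$ is a homomorphism, non-zero because $N$ is cocompact. The real span $W$ of $b(N)$ is $\pi$-invariant, since $b(gng^{-1})=\pi(g)b(n)$. Projecting onto $W$, we may assume that $b$ takes values in the Euclidean space $W$. Using the uniform probability measure on the unit sphere of $W$, define
$$\phi_t(g)=\int e^{it\langle b(g),\xi\rangle}\,d\xi .$$
By rotation invariance, $\phi_t(g^{-1}h)=\int e^{it\langle b(h)-b(g),\xi\rangle}\,d\xi$, so $\phi_t$ is a state.

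Let $V=\overline{b(N)}$. The restriction $\phi_t|_N$ is the pull-back of the Fourier transform of a probability measure on $\widehat V$. This measure is carried by the image of the sphere of radius $t$ under $W\to\widehat V$. That map has discrete kernel, because $V$ spans $W$. So for small distinct $s,t>0$ the measures are mutually singular, and $\|\phi_s-\phi_t\|=2$. This contradicts separability. ∎

### 5.3. The remaining assertions

Assume (2). If $L$ is a compactly generated open subgroup of $G$, then $L\cap G_1$ is compactly generated and has property (S). So $L$ is compact. Thus $G$ is a directed union of compact open subgroups, and in particular is amenable.

*(2) implies (1).* Extend the algebras $A(G_1/N_j)$ by zero and translate them to the cosets of $G_1$. This writes $B(G)$ as a finite sum of closed subalgebras $\mathcal A_i$, each operator amenable by Ruan's theorem. Choose an approximate diagonal for each $\mathcal A_i+\mathbb C1$. Their product in the commutative Banach algebra $B(G)\hat\otimes B(G)$ is an approximate diagonal for $B(G)$.

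*(2) implies (3).* The condition on irreducible representations was noted in §5.2. The group is $\sigma$-compact by (1) and §5.1.

*(3) implies (2).* Let $u\in B(G_1)$. It factors through a second countable quotient $G_1/K$ with $K$ compact. Every irreducible representation of $G_1/K$ is contained in one of the separable representations $L^2(G_1/KN_j)$. So $G_1/K$ has countable dual. By (Q5), $u$ lies in the closed span of coefficients of irreducible representations, hence in $\sum_jA(G_1/N_j)$.

*The final statement of Theorem A.* Since $G$ is $\sigma$-compact, the directed union above can be taken to be an increasing sequence. Complete reducibility and closedness of ranges were proved in §5.1 for an open normal subgroup $G_1$ of finite index. Closedness of ranges passes to $G$ at once. So does complete reducibility: every representation $\pi$ of $G$ is contained in $\operatorname{Ind}_{G_1}^G(\pi|_{G_1})$, and a representation induced from an irreducible representation of $G_1$ has finite-dimensional commutant. ∎

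*Proof of Corollary B.* If $G$ is compact, then $B(G)=A(G)$ is operator amenable. Conversely, let $B(G)$ be operator amenable. By Theorem A, every compact subset of $G$ lies in a compact open subgroup. This settles the compactly generated case.

A compact invariant neighbourhood of $e$ generates a compact open normal subgroup $K$. The discrete group $G/K$ has a square-integrable irreducible representation, so it is finite. This covers discrete groups. It also covers Lie groups, whose identity component is open and, by Theorem A, compact.

If $G$ is maximally almost periodic, it maps injectively onto a closed subgroup of a compact group. It is then compact by the open mapping theorem. ∎

## 6. There is no Borel criterion

We prove Theorem E. The examples, like $\mathbb Q_p\rtimes\mathbb Z_p^\times$, are semidirect products of an abelian group by a compact group.

Define finite $\mathbb F_2$-vector spaces by
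$$X_0=\mathbb F_2,\qquad X_n=X_{n-1}\oplus W_n,$$
where $W_n$ is the space of all functions $X_{n-1}\to\mathbb F_{2^n}$. Let $X=\varprojlim X_n$, and let $V$ be its countable dual group. Let $\mathbf K$ be the profinite group of automorphisms of $X$ that induce an automorphism of every $X_n$. Put $\mathbf G=V\rtimes\mathbf K$.

For binary words $\sigma$ of length $n$, define non-empty disjoint sets $O_\sigma\subset X_n\setminus\{0\}$ by $O_\varnothing=\{1\}$ and
$$O_{\sigma0}=\{(x,w):x\in O_\sigma,\ w(x)\neq0\},\qquad O_{\sigma1}=\{(x,w):x\in O_\sigma,\ w(x)=0\}.$$
For $\alpha\in\{0,1\}^{\mathbb N}$, the set $O_\alpha=\varprojlim O_{\alpha|n}\subset X$ is non-empty and has Haar measure
$$\frac12\prod_{\alpha_n=0}(1-2^{-n})\prod_{\alpha_n=1}2^{-n}.$$
This is positive when $\alpha$ lies in the set $\mathcal Q$ of eventually zero sequences.

**The groups.** Let $F\subset\{0,1\}^{\mathbb N}$ be non-empty and compact, and put $S_n=\bigcup_{\alpha\in F}O_{\alpha|n}$. We define groups $K_n\le GL(X_n)$ preserving $S_n$. Let $K_0$ be trivial. Put
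$$\mathfrak a_n=\{R\in\operatorname{Hom}_{\mathbb F_2}(X_{n-1},W_n):\ (Ry)(y)=0\text{ for all }y\in S_{n-1}\},$$
and let $K_n$ consist of the maps
$$(x,w)\mapsto\big(kx,\ c\,(w+Rx)\circ k^{-1}\big),\qquad k\in K_{n-1},\quad c\in\mathbb F_{2^n}^\times,\quad R\in\mathfrak a_n .$$
This is a group, since $K_{n-1}$ preserves $S_{n-1}$ and therefore normalizes $\mathfrak a_n$.

Distinct non-zero vectors are linearly independent over $\mathbb F_2$. So for $0\neq x\in X_{n-1}$,
$$\mathfrak a_nx=\begin{cases}\{w:w(x)=0\}&\text{if }x\in S_{n-1},\\ W_n&\text{if }x\notin S_{n-1}.\end{cases}$$
By induction this has two consequences.

- Each $O_{\alpha|n}$ with $\alpha\in F$ is a $K_n$-orbit. In particular, $K_n$ preserves $S_n$.
- The preimage in $X_n$ of a non-zero $K_{n-1}$-orbit outside $S_{n-1}$ is a single $K_n$-orbit outside $S_n$.

Put $K_F=\varprojlim K_n\le\mathbf K$ and $G_F=V\rtimes K_F$. By compactness, the $K_F$-orbits in $X$ are the inverse limits of the $K_n$-orbits. They are therefore $\{0\}$, the sets $O_\alpha$ with $\alpha\in F$, and some open sets.

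The image $K_n$ of $K_F$ in $GL(X_n)$ depends only on the prefixes of length $n$ of the elements of $F$. So $F\mapsto G_F$ is continuous from the Vietoris topology to the Chabauty topology.

**Their representations.** By Mackey's theory, the restriction to $V$ of an irreducible representation $\pi$ of $G_F$ has spectral measure equivalent to the invariant measure on one orbit, and every orbit occurs.

Suppose that $F\subset\mathcal Q$. Then all non-zero orbits have positive Haar measure. So either $\pi$ factors through the compact group $G_F/V$, or $\pi|_V$ is contained in a multiple of $\lambda_V$. In the second case,
$$\pi\subset\pi\otimes\lambda_{G_F/V}\cong\operatorname{Ind}_V^{G_F}(\pi|_V)$$
is contained in a multiple of $\lambda_{G_F}$, hence in $\lambda_{G_F}$. By Theorem A, $B(G_F)$ is operator amenable.

Suppose that $F$ is uncountable. Then $G_F$ has uncountably many inequivalent irreducible representations, so $B(G_F)$ is not separable. By Theorem A, it is not operator amenable.

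**Conclusion.** If the set in Theorem E were Borel, then
$$\{F:B(G_F)\text{ is operator amenable}\}$$
would be a Borel family of countable compact sets containing every non-empty compact subset of $\mathcal Q$. On an analytic family of countable compact sets, the Cantor–Bendixson rank is bounded below $\omega_1$ [Ke, §§34–35]. But $\mathcal Q$ is homeomorphic to the rationals, so it has compact subsets of arbitrarily large countable rank. This contradiction proves Theorem E. ∎
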